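\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Prf}{\noindent{\bf Proof}}
\newcommand{\hf}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[Laminations in tori and K3 surfaces]{Laminations without invariant
measure in complex tori and K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


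\begin{abstract}
The familiar laminations by Riemann surfaces in a two-dimensional complex
torus are linear or contain a compact curve, and so carry a transverse
invariant measure. In this paper, we construct in every such torus a minimal
lamination which carries none. Its transversals are Cantor sets, its Hausdorff
dimension is as close to $2$ as we wish, and its complement is Stein. We obtain
minimal laminations without invariant measure also in every Kummer surface and
in every K3 surface with irrational period plane. In particular they exist in
K\"ahler surfaces which contain no compact curve.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a complex surface. A non-empty compact set $\Lambda\subset S$ is
called a {\it lamination} if each of its points has a bidisc neighbourhood in
which $\Lambda$ is a union of pairwise disjoint graphs $w=f_\alpha(z)$ of
holomorphic functions. The graphs join up to form Riemann surfaces, the
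{\it leaves}, and $\Lambda$ is {\it minimal} if every leaf is dense in it. A
smooth compact curve is a lamination. It is a well-known problem to decide
which other laminations a homogeneous K\"ahler surface can contain. For its
origin, in the case of the projective plane, see \cite{CLS}, \cite{Ghys2} and
\cite{FS}. In higher dimensions there are many examples \cite{Ghys2}
\cite{FSW}, but in a surface a crossing of two leaves cannot be removed by
general position.

We are concerned with this problem for complex tori. Ghys \cite{Ghys1}
classified their nonsingular holomorphic foliations of codimension one, and
Ohsawa \cite{Ohsawa} studied their real analytic Levi-flat hypersurfaces. The
examples occurring there are linear or have a compact leaf, so they carry a
transverse measure invariant under holonomy. Following Forn{\ae}ss and Sibony
\cite{FS}, P\'erez-Garrand\'es \cite{PG} proved that a transversally Lipschitz
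lamination in a two-dimensional torus which directs no closed positive current
directs a unique harmonic current of mass one. As far as we know, it has
remained open whether any lamination in such a torus is without invariant
measure, and even whether a torus without curves contains a lamination with
non-linear leaves. In K3 surfaces, Koike and Uehara \cite{KU} constructed
Levi-flat hypersurfaces with linear foliations, and Lequen \cite{Lequen} showed
that almost every K3 surface contains some. These also have invariant measures.

In this paper, we answer both questions, for every two-dimensional torus. Call
a lamination {\it exceptional} if it is minimal, its transversals are Cantor
sets, it has no non-zero transverse invariant measure, and it is transversally
Lipschitz. The last condition means that locally
$|f_\alpha(z)-f_\beta(z)|\le C|f_\alpha(z')-f_\beta(z')|$ for all
$\alpha,\beta,z,z'$. The contents are as follows.

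In Section 1, we start from three lines in $(\bbC^*)^2$, each of them a pair of
pants, and from three involutions which identify their ends. The involutions
define a torus $A_\varepsilon$ and its quotient by $\pm1$. In this quotient the
lines form, up to a small error, a branched surface. Each line has one incoming
and two outgoing ends, and two outgoing ends merge into each incoming one. We
then describe the holomorphic curves near the lines by their Laurent expansions
at the ends.

In Section 2, we split the branched surface into a Cantor set of holomorphic
pairs of pants whose ends match exactly. The main point is that these curves are
pairwise disjoint (Proposition~\ref{disjoint}). Everything is done for
arbitrary gluing maps near the given ones.

In Section 3, we recall some facts on the moduli of tori and K3 surfaces. In
Section 4, we use them to pass from an open set of surfaces to the following
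main result.

\begin{theorem}\label{main} Let $0<\kappa<1$.\par
(i) Every two-dimensional complex torus contains an exceptional lamination of
Hausdorff dimension less than $2+\kappa$.\par
(ii) The same is true of every Kummer surface, and of every K3 surface $S$ such
that $H^{2,0}(S)\oplus H^{0,2}(S)$ contains no non-zero class of
$H^2(S,\bbQ)$.\par
(iii) In case (i), the complement of the lamination is a Stein manifold.
\end{theorem}

The closest earlier construction is Deroin's \cite{Deroin}. Using branched
surfaces, he obtained minimal laminations with Cantor transversals in $\bbP^2$
whose leaves are holomorphic for an almost complex structure near the standard
one. Here the complex structure is prescribed. Gluing two ends of a pair of
pants to one goes back to Hirsch \cite{Hirsch}, and $A_\varepsilon$ is modelled
on the degenerations of Mumford \cite{Mumford}. The passage from an open set of
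K3 surfaces to almost all of them follows \cite{Lequen}.

As an application, a torus without curves, which has no Stein Zariski open
subset, still has a Stein open subset whose complement has Hausdorff dimension
arbitrarily close to that of a curve.

\begin{notation} {\rm The indices $a,b$ run through $\bbZ/3$. We write\par
$A(r,R)$: the annulus $r<|z|<R$;\par
$\|f\|$: the supremum norm of a function on its domain;\par
$H^+$: the bounded holomorphic functions on $|z|<4$;\par
$H^-$: the bounded holomorphic functions on $|z|>1/4$ vanishing at $\infty$;\par
$\rho(m)$: the coefficient of $z^{-1}$ in $m\in H^-$;\par
$\pi_+,\pi_-$: the non-negative and the negative part of a Laurent series.\par
There are two parameters $\varepsilon>0$ and $\delta\ge0$, and
$\eta=\varepsilon+\delta$ is always assumed small enough. The constants in
$O(\cdot)$ do not depend on $\varepsilon$ or $\delta$. We often use Cauchy's
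estimates in the following form: a holomorphic map of size $O(t)$ on a ball of a
Banach space has first and second derivatives $O(t)$ on any fixed smaller
ball.}
\end{notation}

\section{Three lines in a torus and the curves near them}

We first describe the model explicitly, and then define its perturbations.

\subsection{}
Let $G\subset\bbP^2$ be the group of points $[X_0:X_1:X_2]$ with
$X_0X_1X_2\neq0$, and let $\|X\|=\max|X_a|$. For each $a$, the characters
$$\xi_a=X_{a+2}/X_{a+1},\qquad y_a=X_a/X_{a+1}$$
identify $G$ with $(\bbC^*)^2$. Let $\ell_b$ be the line defined by
$$L_b=X_{b+1}+X_{b+2}-X_b .$$
It meets $X_b=0$ at $\xi_b=-1$, and we call this its {\it incoming end}. For
$a\neq b$ it meets $X_a=0$ at $\xi_a=1$, and we call these its {\it outgoing
ends}. Near these points we use the charts
\begin{align*}
\varphi_a^+(z,w)&:\quad y_a=\varepsilon z,\qquad \xi_a=1+\varepsilon zw,\\
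\varphi_a^-(z,w)&:\quad y_a=\varepsilon/z,\qquad \xi_a=-1/(1+\varepsilon zw).
\end{align*}

Let $c_a\in G$ be the point $(\xi_a,y_a)=(-1,\varepsilon^2)$, and let
$\iota_a(P)=c_aP^{-1}$. Then $\iota_a$ is an involution and
$\varphi_a^-=\iota_a\varphi_a^+$. Let $W$ be the group generated by the
$\iota_a$. Its subgroup $W^+$ of index two is generated by the translations by
$c_0/c_1$ and $c_1/c_2$. Define a map to the plane $t_0+t_1+t_2=0$ by
$$\Log=(t_0,t_1,t_2),\qquad t_a=\log|y_a|\,/\log(1/\varepsilon).$$
Let $e_a$ be the point with $(t_a,t_{a+1},t_{a+2})=(-1,0,1)$.

\begin{lemma}\label{tiling}
(i) $A_\varepsilon=G/W^+$ is a compact complex torus, on which $W/W^+$ acts as
$\pm1$ for a suitable choice of origin.\par
(ii) The triangle $e_0e_1e_2$ has a convex open neighbourhood $N$, independent
of $\varepsilon$, such that only $1,\iota_0,\iota_1,\iota_2\in W$ can send a
point of $\Log^{-1}(N)$ into $\Log^{-1}(N)$.
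\end{lemma}

\Prf. We have $\Log c_a=2e_a$. The vectors $e_0-e_1$ and $e_1-e_2$ are
independent, which gives (i) and shows that $W$ acts faithfully on the plane.
There $\iota_a$ is the half-turn about $e_a$. Since $\sum e_a=0$, the $e_a$ are
the midpoints of the sides of the triangle $\Theta$ with vertices $-2e_a$. So
the triangles $\gamma\Theta$, $\gamma\in W$, tile the plane. The triangle
$e_0e_1e_2$ meets $\partial\Theta$ only at the $e_a$, and $e_a$ lies only in the
tiles $\Theta$ and $\iota_a\Theta$. As the action is properly discontinuous, any
small convex neighbourhood will do. \hf

Let $S_\varepsilon$ be the smooth part of $G/W=A_\varepsilon/\pm1$.

\subsection{}
Next we perturb the lines in the relatively compact regions
$$\Pi(r)=\{P\in G:\ |y_a(P)|>r\varepsilon\mbox{ for all }a\}.$$
A {\it datum} is a triple $d=(p,m_1,m_2)\in H^+\times H^-\times H^-$ of
functions of norm less than $20$. Put $n_i(z)=zm_i(z)$. By the maximum principle
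$\|n_i\|\le\|m_i\|/4$, and $n_i(\infty)=\rho(m_i)$. Fix $b$, write
$(X,Y,Z)=(X_{b+1},X_{b+2},X_b)$, and set
\begin{equation}\label{U}
U_d=-\varepsilon^2\frac{XY}{Z}\,p\Big(\frac{\varepsilon X}{Z}\Big)
-\varepsilon Y n_1\Big(\frac{X}{\varepsilon Y}\Big)
+\varepsilon X n_2\Big(\frac{Y}{\varepsilon Z}\Big).
\end{equation}
This function is homogeneous of degree one, holomorphic over $\Pi(1/4)$, linear
in $d$, and of size $O(\varepsilon)\|X\|$. Let $C_b(d)\subset\Pi(1/4)$ be the
curve $L_b=U_d$. Put $s_1=1$ and $s_2=-1$.

\begin{lemma}\label{ends}
(i) For $i=1,2$, the part of $C_b(d)$ where $|y_{b+i}|<8\varepsilon$ is, in the
chart $\varphi^+_{b+i}$, the graph of a function $w=h_i(d)(z)$ on $A(1/4,8)$.
We have
\begin{equation}\label{h}
h_i(d)=s_i+m_i+R_i(m_1,m_2)+s_i\varepsilon^2p(0)+O(\varepsilon^3),
\end{equation}
where $R_i=O(\varepsilon)$ does not depend on $p$.\par
(ii) The part where $|y_b|<8\varepsilon$ is, in the chart $\varphi_b^-$, the
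graph of a function $w=g(d)(z)$ on $A(1/8,4)$. We have
\begin{equation}\label{g}
g(d)=p+z^{-2}+\big(\rho(m_1)+\rho(m_2)\big)z^{-1}+O(\varepsilon).
\end{equation}

(iii) The functions $h_i(d)$ and $g(d)$ have norm less than $200$. They and the
error terms depend holomorphically on $d$.
\end{lemma}

\Prf. At a point of $C_b(d)$ with $|y_a|<8\varepsilon$, both $X_a$ and $L_b$ are
$O(\varepsilon)\|X\|$. Hence $\xi_a=1+O(\varepsilon)$ if $a\ne b$, and
$\xi_a=-1+O(\varepsilon)$ if $a=b$. So the point has $w=O(1)$ in the
corresponding chart.

Put $V=1+\varepsilon zw$. In the charts $\varphi^+_{b+1}$, $\varphi^+_{b+2}$ and
$\varphi^-_b$, the point $[X:Y:Z]$ is $[\varepsilon z:1:V]$,
$[V:\varepsilon z:1]$ and $[1:-1/V:\varepsilon/z]$ respectively. The equation
$L_b=U_d$ becomes
\begin{align}
w&=1+m_1(z)-\varepsilon n_2\Big(\frac1{\varepsilon V}\Big)
  +\frac{\varepsilon^2}{V}\,p\Big(\frac{\varepsilon^2z}{V}\Big),\label{e1}\\
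w&=-1+Vm_2(z)-\varepsilon n_1\Big(\frac V{\varepsilon^2z}\Big)
  -\varepsilon^2Vp(\varepsilon V),\label{e2}\\
w&=p(z)+\frac V{z^2}+\frac1z\,n_1\Big(-\frac V\varepsilon\Big)
  +\frac Vz\,n_2\Big(-\frac z{\varepsilon^2V}\Big).\label{e3}
\end{align}
For $w$ in any fixed disc, the right hand sides equal, up to $O(\varepsilon)$,
$$1+m_1,\qquad -1+m_2,\qquad p+z^{-2}+(\rho(m_1)+\rho(m_2))z^{-1}.$$
These do not involve $w$ and have norm at most $164$. So the right hand sides
are $O(\varepsilon)$-Lipschitz in $w$, and each equation has a unique solution
in the disc, provided its radius is at least $200$. The solution is holomorphic
in $z$ and $d$. This gives the graphs, (ii) and (iii). Finally, let
$s_i+m_i+R_i$ be the solution of (\ref{e1}) or (\ref{e2}) for $p=0$. The term
containing $p$ is $s_i\varepsilon^2p(0)+O(\varepsilon^3)$, and (\ref{h}) follows
from the Lipschitz bound. \hf

\begin{lemma}\label{pants}
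At a point of $\Pi(1/3)$ where $|X_a|=\|X\|$, we have
$\partial(L_b-U_d)/\partial X_a=\pm1+O(\varepsilon)$. The curve
$C_b(d)\cap\Pi(1/2)$ is smooth, and is diffeomorphic to a sphere with three
discs removed.
\end{lemma}

\Prf. In logarithmic coordinates, $\Pi(1/4)$ contains a polydisc of fixed radius
about each point of $\Pi(1/3)$. So
$X_a\,\partial U_d/\partial X_a=O(\varepsilon)\|X\|$, which is the first
assertion. Thus the curves $C_b(sd)$, $0\le s\le1$, are smooth in $\Pi(1/3)$. By
Lemma~\ref{ends} they cross $\partial\Pi(1/2)$ transversally along three
circles. Hence their parts in $\Pi(1/2)$ are all diffeomorphic to
$\ell_b\cap\Pi(1/2)$. \hf

\subsection{}
Now we say which surfaces are close to the model. Put
$$B=A(1/10,10)\times\{|w|<400\},\qquad B'=A(1/11,11)\times\{|w|<401\}.$$
Let $\calK\subset G$ be the closure of the union of all the curves
$C_b(d)\cap\Pi(1/2)$. Let $\calK'$ be the union of $\calK$ and the six sets
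$\varphi_a^\pm(\overline{B'})$. Both are compact.

\begin{definition}\label{chart}
A $\delta$-chart in a complex surface $S$ is a locally biholomorphic map $\Psi$
from a neighbourhood of $\calK'$ to $S$, together with holomorphic maps
$\sigma_a:B\to B'$, such that\par
(i) $|\sigma_a-\mathrm{id}|\le\delta$ and
$\Psi\varphi_a^+=\Psi\varphi_a^-\sigma_a$ on $B$;\par
(ii) two distinct points of $\calK$ with the same image are of the form
$\varphi_a^+(v)$ and $\varphi_a^-(\sigma_a(v))$, for some $a$ and some $v\in B$.
\end{definition}

\begin{proposition}\label{model}
There is a Stein open set $\calV$ with $\calK'\subset\calV\subset G$, on which
the quotient map is a $0$-chart $\Psi_0:\calV\to S_\varepsilon$.
\end{proposition}

\Prf. Let
$$\calV=\{P\in\Log^{-1}(N):\
|L_0L_1L_2|<\varepsilon^{-1/2}|X_0X_1X_2|\}.$$
It is Stein, since $\Log^{-1}(N)$ is a logarithmically convex Reinhardt domain.

At a point of $\calK'$, some $L_b$ is $O(\varepsilon)\|X\|$, and all $|y_a|$ are
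at least $\varepsilon/11$. Hence
\begin{equation}\label{size}
\mbox{two of the $|X_a|$ are at least $\|X\|/3$, and the third is at least
$\varepsilon\|X\|/33$.}
\end{equation}
So $L_0L_1L_2/X_0X_1X_2=O(1)$ there, and $\Log$ takes the point to within
$O(1/\log(1/\varepsilon))$ of a segment $[0,e_a]$. Thus $\calK'\subset\calV$.

By Lemma~\ref{tiling}, a point of $\Log^{-1}(N)$ with non-trivial stabilizer is
fixed by some $\iota_a$. It has
$[X_a:X_{a+1}:X_{a+2}]=[\pm\varepsilon:1:\pm\sqrt{-1}]$. There
$|L_0L_1L_2/X_0X_1X_2|$ is asymptotic to $2\sqrt2/\varepsilon$, so the point is
not in $\calV$. Therefore $\Psi_0$ is locally biholomorphic.

Condition (i) holds with $\sigma_a=\mathrm{id}$. If two distinct points of
$\calK$ have the same image, they are exchanged by some $\iota_a$. Both then
satisfy $\varepsilon/2\le|y_a|\le2\varepsilon$, and (ii) follows from
Lemma~\ref{ends}. \hf

\section{Cantor families of curves and their laminations}

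In this section we fix a $\delta$-chart $\Psi$ in a surface $S$, and construct a
lamination in its image.

Let $K$ be the Cantor set of all sequences $\alpha=(\alpha_0,\alpha_1,\dots)$ in
$\bbZ/3$ with $\alpha_j\ne\alpha_{j+1}$ for all $j$. Let
$\tau\alpha=(\alpha_1,\alpha_2,\dots)$, and for $a\ne\alpha_0$ let
$a\alpha=(a,\alpha_0,\alpha_1,\dots)$. Denote by $n(\alpha,\beta)$ the number of
initial letters which $\alpha$ and $\beta$ have in common. We look for curves
$C_\alpha$ near $\ell_{\alpha_0}$, such that the outgoing end $a$ of $C_\alpha$
is glued to the incoming end of $C_{a\alpha}$.

\subsection{The gluing equations}

Let $h$ be holomorphic on $A(1/4,8)$ with $\|h\|<300$. The first coordinate
$\tilde z$ of $\sigma_a(z,h(z))$ is $z+O(\delta)$. So $z\mapsto\tilde z$ is
injective on $A(1/3,6)$, with image containing $A(1/2,4)$. Hence $\sigma_a$
transforms the graph of $h$ into a curve which, over $A(1/2,4)$, is the graph of
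a function $\calG_ah$. In the same way, $\sigma_a$ has an inverse close to the
identity on $A(1/9,9)\times\{|w|<350\}$. This transforms the graph of a function
$g$ on $A(1/8,4)$ with $\|g\|<300$ into the graph of a function $\calG'_ag$ over
$A(1/4,2)$. Both transforms are holomorphic, and
\begin{equation}\label{transform}
\calG_ah=h+O(\delta),\qquad \calG'_ag=g+O(\delta).
\end{equation}

The unknowns are functions $p_\alpha\in H^+$ and $m_\alpha\in H^-$, for
$\alpha\in K$, of norm at most $18$. For $\alpha$ with $\alpha_0=b$, let
$i\in\{1,2\}$ be given by $\alpha_0=\alpha_1+i$, and put
\begin{gather*}
d_\alpha=(p_\alpha,m_{(b+1)\alpha},m_{(b+2)\alpha}),\qquad
C_\alpha=C_b(d_\alpha),\\
g_\alpha=g(d_\alpha),\qquad h_\alpha=h_i(d_{\tau\alpha}),\qquad s_\alpha=s_i.
\end{gather*}
Thus $g_\alpha$ describes the incoming end of $C_\alpha$, and $h_\alpha$
describes the outgoing end of $C_{\tau\alpha}$ which is to be glued to it. Note
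that $h_\alpha=s_\alpha+m_\alpha+O(\varepsilon)$. The {\it gluing equations} are
\begin{equation}\label{glue}
\pi_+(g_\alpha-\calG_{\alpha_0}h_\alpha)=0,\qquad
\pi_-(h_\alpha-\calG'_{\alpha_0}g_\alpha)=0.
\end{equation}
The first projection is bounded from the bounded holomorphic functions on
$A(1/2,4)$ to $H^+$, and the second from those on $A(1/4,2)$ to $H^-$. This is
the reason for using both transforms.

\begin{lemma}\label{match}
The equations {\rm(\ref{glue})} imply $g_\alpha=\calG_{\alpha_0}h_\alpha$ on
$A(1/2,4)$ and $h_\alpha=\calG'_{\alpha_0}g_\alpha$ on $A(1/4,2)$.
\end{lemma}

\Prf. We drop the indices and write $\sigma=(\sigma',\sigma'')$. On
$A(3/4,3/2)\times\{|w|<300\}$, the function $F=\sigma''-g\circ\sigma'$ vanishes
on the graph of $\calG'g$, and $\partial F/\partial w=1+O(\delta)$. Evaluating it
on the graph of $h$, we obtain
$$(\calG h-g)(\tilde z)=(1+O(\delta))\,(h-\calG'g)(z).$$
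Suppose that the two sides are not identically zero. Choose a circle $|z|=r$,
with $r$ near $1$, on which they do not vanish. By (\ref{glue}), $h-\calG'g$
extends holomorphically to the inside of the circle, so the right side has
winding number at least $0$. The point $\tilde z$ describes a positively oriented
Jordan curve, and $\calG h-g$ extends to its outside with a zero at $\infty$. So
the left side has winding number at most $-1$. This is a contradiction. \hf

\begin{proposition}\label{exist}
Fix $0<\theta<1/2$. For $\eta$ small enough, the gluing equations have a solution
with
\begin{equation}\label{approx}
p_\alpha=s_\alpha+O(\eta),\qquad m_\alpha=z^{-2}+O(\eta),
\end{equation}
and $\|p_\alpha-p_\beta\|+\|m_\alpha-m_\beta\|=O(\theta^{n(\alpha,\beta)})$. The
constants may depend on $\theta$.
\end{proposition}

\Prf. Give $K$ the metric $\theta^{n(\alpha,\beta)}$. We work in the Banach space
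of Lipschitz maps $\alpha\mapsto(p_\alpha,m_\alpha)$, with the sum of the
supremum norm and the Lipschitz constant as norm. By (\ref{h}), (\ref{g}) and
(\ref{transform}), the equations read
\begin{equation}\label{fixed}
p_\alpha=s_\alpha+E^+_\alpha,\qquad
m_\alpha-z^{-1}\sum_{a\ne\alpha_0}\rho(m_{a\alpha})=z^{-2}+E^-_\alpha .
\end{equation}
Here $E^\pm_\alpha$ is the value at $(d_\alpha,d_{\tau\alpha})$ of a holomorphic
map of size $O(\eta)$, defined on all pairs of data and depending only on
$\alpha_0$ and $\alpha_1$. Its first two derivatives are $O(\eta)$ on data of
norm at most $18$. The maps $\tau$ and $\alpha\mapsto a\alpha$ are Lipschitz. It
follows that, on the unit ball of our Banach space about $(s_\alpha,z^{-2})$, the
map $(p,m)\mapsto(E^+,E^-)$ has size $O(\eta)$ and Lipschitz constant $O(\eta)$.

Consider the following operator on scalar Lipschitz functions:
$$(Mr)(\alpha)=\sum_{a\neq\alpha_0}r(a\alpha).$$
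It preserves the three-dimensional space of functions of $\alpha_0$, where its
eigenvalues are $2,-1,-1$. The quotient by this space is normed by the Lipschitz
constant taken over pairs with $\alpha_0=\beta_0$. For this norm
$\|M\|\le2\theta<1$. Hence $1-M$ is invertible. So is the linear operator in the
second equation of (\ref{fixed}). Indeed, for a right hand side $e$, the solution
is $m=e+z^{-1}M(1-M)^{-1}\rho(e)$. For $e=z^{-2}$ it is $z^{-2}$. The contraction
principle now gives the result. \hf

\subsection{The curves are pairwise disjoint}

Two curves near the same line could be expected to meet, as two lines do. To
exclude this we need a lower bound for their difference. We first show that the
differences of the $m$'s are negligible.

\begin{lemma}\label{cone}
There is an absolute constant $\theta\in(0,1/2)$ for which the solution of
Proposition~\ref{exist} has the following property. If $\alpha_0=\beta_0\ne a$
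and $q=p_\alpha-p_\beta$, then
\begin{align*}
m_{a\alpha}-m_{a\beta}&=O(\eta\varepsilon^2)\|q\|,\\
p_{a\alpha}-p_{a\beta}&=\pm\varepsilon^2q(0)+O(\eta\varepsilon^2)\|q\|.
\end{align*}
\end{lemma}

\Prf. For a finite word $\gamma$ with $\gamma\alpha\in K$, write
$\Delta p_\gamma=p_{\gamma\alpha}-p_{\gamma\beta}$, and likewise for $m$, $g$ and
$h$. Let $P_n$ and $M_n$ be the maxima of $\|\Delta p_\gamma\|$ and
$\|\Delta m_\gamma\|$ over the words of length $n$. So $P_0=\|q\|$.

Let $\gamma$ have length $n\geq1$, and let $\gamma'$ be $\gamma$ without its first
letter. The sequences $\gamma\alpha$ and $\gamma\beta$ have the same first two
letters. So Cauchy's estimates applied to (\ref{h}) and (\ref{g}) give
\begin{align*}
\Delta h_\gamma&=\Delta m_\gamma\pm\varepsilon^2\Delta p_{\gamma'}(0)
 +O(\varepsilon)M_n+O(\varepsilon^3)P_{n-1},\\
\Delta g_\gamma&=\Delta p_\gamma
 +z^{-1}\sum_{b\ne\gamma_0}\rho(\Delta m_{b\gamma})
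 +O(\varepsilon)(P_n+M_{n+1}).
\end{align*}
By (\ref{transform}), applying $\calG$ or $\calG'$ alters these differences by
$O(\delta)\|\Delta h_\gamma\|$ or $O(\delta)\|\Delta g_\gamma\|$. Therefore the
gluing equations give
\begin{align}
\Delta p_\gamma&=\pm\varepsilon^2\Delta p_{\gamma'}(0)
 +O(\eta)(\varepsilon^2P_{n-1}+P_n+M_n+M_{n+1}),\label{dp}\\
\Delta m_\gamma&=O(1)M_{n+1}+O(\eta)(\varepsilon^2P_{n-1}+P_n+M_n).\nonumber
\end{align}
Take maxima, absorb the small terms, and substitute the first inequality into the
second. For $n\ge1$ we obtain
\begin{align*}
P_n&\le C\varepsilon^2P_{n-1}+C\eta(M_n+M_{n+1}),\\
M_n&\le CM_{n+1}+C\eta\varepsilon^2P_{n-1}.
\end{align*}
We have used only that the unknowns have norm at most $18$. So $C\ge1$ is an
absolute constant, independent of $\theta$.

Now choose $\theta=1/(4C)$. Since $P_n$ and $M_n$ are $O(\theta^n)$, the sums
$$\mathbf P=\sum_{n\ge0}(2C)^nP_n,\qquad\mathbf M=\sum_{n\ge1}(2C)^nM_n$$
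are finite. They satisfy
$$\mathbf M\le\tfrac12\mathbf M+2C^2\eta\varepsilon^2\mathbf P,\qquad
\mathbf P\le P_0+2C^2\varepsilon^2\mathbf P+2C\eta\mathbf M.$$
Thus $\mathbf P\le2P_0$ and $\mathbf M=O(\eta\varepsilon^2)P_0$. This proves the
first estimate, and shows that $P_1=O(\varepsilon^2)P_0$. The second estimate is
then (\ref{dp}) for $n=1$. \hf

From now on we fix this value of $\theta$ and this solution.

\begin{proposition}\label{disjoint}
(i) Let $\alpha\neq\beta$ and $\alpha_0=\beta_0$, and put
$c=p_\alpha(0)-p_\beta(0)$. Then $0<|c|\le3(2\varepsilon^2)^{n(\alpha,\beta)-1}$.
On $\calK$ we have, in the notation of {\rm(\ref{U})},
\begin{equation}\label{diff}
U_{d_\alpha}-U_{d_\beta}=-\varepsilon^2c\,\frac{XY}{Z}\,(1+O(\eta)).
\end{equation}

(ii) The curves $C_\alpha\cap\Pi(1/2)$, $\alpha\in K$, are pairwise disjoint.
\end{proposition}

\Prf. (i) We prove the bounds on $c$ by induction on $n(\alpha,\beta)$, together
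with the estimate
\begin{equation}\label{const}
p_\alpha-p_\beta=c\,(1+O(\eta)).
\end{equation}
If $n(\alpha,\beta)=1$, then $s_\alpha=-s_\beta$. So
$p_\alpha-p_\beta=\pm2+O(\eta)$ by (\ref{approx}). If (\ref{const}) holds for
$\alpha,\beta$, then $\|p_\alpha-p_\beta\|\le2|c|$, and Lemma~\ref{cone} gives
$$p_{a\alpha}-p_{a\beta}=\pm\varepsilon^2c\,(1+O(\eta)).$$
Only the bound $2|c|$ enters this step, so the constant in $O(\eta)$ does not grow
during the induction.

By (\ref{const}), the first term of (\ref{U}) contributes the right hand side of
(\ref{diff}). By Lemma~\ref{cone}, the other two terms contribute
$O(\eta\varepsilon^3)|c|(|X|+|Y|)$. By (\ref{size}), both $Z/X$ and $Z/Y$ are
$O(1/\varepsilon)$ on $\calK$. So this contribution is
$O(\eta)\,\varepsilon^2|cXY/Z|$, and (\ref{diff}) follows.

(ii) If $\alpha_0=\beta_0$, this follows from (\ref{diff}). Otherwise let $a$ be
the third index. At a common point, $L_{a+1}$ and $L_{a+2}$ are both
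$O(\varepsilon)\|X\|$. So the point is $\varphi_a^+(z,w)$ with $|z|>1/2$ and
$z,w=O(1)$. One of the two curves is given there by (\ref{e1}) and the other by
(\ref{e2}). By (\ref{approx}), we obtain both $w=1+z^{-2}+O(\eta)$ and
$w=-1+z^{-2}+O(\eta)$, which is impossible. \hf

\subsection{The lamination and its holonomy}

Put
$$E=\bigcup_{\alpha\in K}C_\alpha\cap\Pi(1/2),\qquad\Lambda=\Psi(E).$$

\begin{proposition}\label{lamination}
The set $\Lambda$ is an exceptional lamination in $S$. Its Hausdorff dimension is
at most $2+\log2/\log(1/(2\varepsilon^2))$.
\end{proposition}

\Prf. First we consider $E$. Near a point of $C_\alpha\cap\Pi(1/2)$, by
Lemma~\ref{pants} and Proposition~\ref{disjoint} (ii), it is a union of disjoint
holomorphic graphs $f_\beta$. They depend continuously on $\beta$, which runs
through a neighbourhood of $\alpha$ in $K$. By (\ref{diff}) and
Lemma~\ref{pants}, $|f_\beta-f_{\beta'}|$ is everywhere comparable to
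$|p_\beta(0)-p_{\beta'}(0)|$, with constants independent of $\beta$ and $\beta'$.
So $E$ is transversally Lipschitz, with Cantor transversals. Grouping the
sequences by their first $n$ letters, we can cover any compact part of $E$ by at
most $\mathrm{const}\cdot2^nr^{-2}$ balls of radius $r=(2\varepsilon^2)^n$. This
gives the bound on the dimension.

Next we glue. Let $E'=E\cap\overline{\Pi(2/3)}$, a compact set. A point of
$E\setminus E'$ lies on an end, with $\varepsilon/2<|y_a|<2\varepsilon/3$. By
Lemma~\ref{match}, it has the same image as a point on the matching end. The
latter has $|y_a|>\varepsilon$ and belongs to $E'$. So $\Lambda=\Psi(E')$ is
compact.

Suppose that $P\ne P'$ in $E'$ have the same image. By Definition~\ref{chart}
(ii), we may write $P=\varphi_a^+(v)$ and $P'=\varphi_a^-(\sigma_a(v))$. In these
two charts $E$ consists of the graphs of the $h_\alpha$, respectively of the
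$g_\alpha$, with $\alpha_0=a$. By Lemma~\ref{match}, $\sigma_a$ carries the first
family onto the second near $v$. So the germs of $E$ at $P$ and $P'$ have the same
image. Since $E'$ is compact, the germ of $\Lambda$ at $\Psi(P)$ is exactly this
image. Hence $\Lambda$ is a lamination with the local properties of $E$.

Finally we consider the holonomy. The curves $C_\alpha\cap\Pi(1/2)$ are connected.
So the leaf containing the image of one of them contains the image of
$C_{\gamma\alpha}\cap\Pi(1/2)$, for every word $\gamma$ with $\gamma\alpha\in K$.
These sequences $\gamma\alpha$ are dense in $K$, and therefore $\Lambda$ is
minimal.

Again by connectedness, a transverse invariant measure determines a finite measure
$\nu$ on $K$. It is preserved by the three bijections $\alpha\mapsto a\alpha$ from
$\{\alpha_0\neq a\}$ onto $\{\alpha_0=a\}$. Thus
$$\nu(K)=\sum_a\nu\{\alpha_0=a\}=\sum_a\nu\{\alpha_0\ne a\}=2\nu(K),$$
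and $\nu=0$. \hf

The outcome of this section is the following.

\begin{conclusion}\label{concl}
For every $\kappa>0$ there are $\varepsilon,\delta>0$ such that every complex
surface with a $\delta$-chart contains an exceptional lamination of Hausdorff
dimension less than $2+\kappa$. \hfill$\Box$
\end{conclusion}

\section{Deformations of complex tori and K3 surfaces}

This section collects the known facts that we need. The first one says that a map
from a Stein manifold follows any deformation of its target.

\begin{lemma}\label{siu}
Let $\calS\to T$ be a holomorphic submersion onto a ball about $0\in\bbC^k$, with
fibres $S_t$. Let $\calV$ be a Stein manifold, $\calV'$ a relatively compact open
subset, and $\Psi_0:\calV\to S_0$ a holomorphic map. Then $\Psi_0|_{\calV'}$
extends, for $t$ near $0$, to a holomorphic family of maps $\Psi_t:\calV'\to S_t$.
\end{lemma}

\Prf. The graph of $\Psi_0$ is a closed Stein submanifold of $\calV\times\calS$.
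By Siu's theorem \cite{Siu}, such a submanifold has a Stein neighbourhood. By
Cartan's Theorem B, the coordinate vector fields of $T$ lift to holomorphic vector
fields on this neighbourhood, with zero component along $\calV$. We move the graph
over $\calV'$ by composing their flows. \hf

\begin{lemma}\label{isogeny}
Let $\Omega\subset G\times G$ be a non-empty open set of pairs $(g_1,g_2)$ which
generate lattices in $G$. Then every two-dimensional complex torus is isogenous to
$G/\langle g_1,g_2\rangle$ for some $(g_1,g_2)\in\Omega$.
\end{lemma}

\Prf. Write $G=\bbC^2/\bbZ^2$. Given a real basis $(v_1,\dots,v_4)$ of $\bbC^2$
with $v_1,v_2$ independent over $\bbC$, apply the linear map which sends $v_1,v_2$
to the standard basis. Then $v_3,v_4$ define a point of $G\times G$. The bases for
which this point lies in $\Omega$ form a non-empty open set. If $\Gamma$ is any
lattice in $\bbC^2$, then $\Gamma\otimes\bbQ$ is dense, and so contains such a
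basis. The lattice spanned by it is commensurable with $\Gamma$. \hf

For K3 surfaces we use monodromy in place of isogenies. The {\it period plane} of a
K3 surface $S$ is the oriented real plane spanned by the real and imaginary parts
of a generator of $H^{2,0}(S)$. We call it {\it irrational} if it contains no
non-zero rational class.

\begin{lemma}\label{ergodic}
Let $\calS\to T$ be the Kuranishi family of a K3 surface $S_0$, and let $S$ be a K3
surface with irrational period plane. Then $S\cong S_t$ for values of $t$
arbitrarily close to $0$.
\end{lemma}

\Prf. Choose markings. By the local Torelli theorem, the period map is open on $T$.
A theorem of Verbitsky \cite{Verbitsky}, based on Ratner's work, says that the
orbit of an irrational plane under the orthogonal group of the K3 lattice is dense
in the period domain. So $H^2(S,\bbZ)$ is Hodge isometric to $H^2(S_t,\bbZ)$ for
arbitrarily small $t$. By the global Torelli theorem, $S\cong S_t$. For both
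Torelli theorems see \cite[Chapter VIII]{BHPV}. \hf

\section{Exceptional laminations in complex tori and K3 surfaces}

From now on we fix $0<\kappa<1$, and $\varepsilon,\delta$ as in
Conclusion~\ref{concl}.

\begin{proposition}\label{open}
Let $\calS\to T$ be a holomorphic submersion whose fibre $S_0$ contains
$S_\varepsilon$ as an open subset. Then for all $t$ near $0$, the surface $S_t$
contains an exceptional lamination of Hausdorff dimension less than $2+\kappa$.
\end{proposition}

\Prf. Apply Lemma~\ref{siu} to the map $\Psi_0$ of Proposition~\ref{model}, with
$\calV'\supset\calK'$. It is enough to show that $\Psi_t$ is a $\delta$-chart for
small $t$. Near $\calK'$ the maps $\Psi_t$ are injective on all balls of some fixed
radius. Let $\sigma_{a,t}$ be the branch of
$(\Psi_t\varphi_a^-)^{-1}\Psi_t\varphi_a^+$ which is the identity for $t=0$. It is
defined on $B$ and tends uniformly to the identity. This gives condition (i).

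Suppose that (ii) fails for pairs $P_t\ne P'_t$ in $\calK$, along a sequence
$t\to0$. We may assume that the pairs converge to $P,P'$. By the uniform local
injectivity, $P\ne P'$. Since $\Psi_0(P)=\Psi_0(P')$, we may write
$P=\varphi_a^+(v)$ and $P'=\varphi_a^-(v)$ with $v\in B$. Then
$P_t=\varphi_a^+(v_t)$ with $v_t\to v$. The points $P_t'$ and
$\varphi_a^-(\sigma_{a,t}(v_t))$ both tend to $P'$ and have the same image under
$\Psi_t$. So they are eventually equal, which is a contradiction. \hf

\noindent{\bf Proof of Theorem~\ref{main}}. We begin with a remark on finite
unramified coverings of laminations. Transverse invariant measures can be pulled
back and pushed forward along such a covering. If a lamination has no invariant
measure, then it has no compact leaf. So the transversals of its minimal
sublaminations have no isolated points. It follows that a finite covering, or a free
finite quotient, of an exceptional lamination contains an exceptional lamination.

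(i) Let $c=(c_0,c_1,c_2)\in G^3$ vary near the value chosen in Section 1. The tori
$$A_c=G/\langle c_0/c_1,\,c_1/c_2\rangle$$
form a holomorphic family, with the involution $P\mapsto c_0P^{-1}$. Remove its
fixed points and take the quotient. We obtain a holomorphic submersion with central
fibre $S_\varepsilon$. Apply Proposition~\ref{open}, and take the inverse image in
$A_c$ of the resulting lamination. If the origin of $A_c$ is a fixed point of the
involution, this inverse image is invariant under $-1$ and avoids the $2$-torsion
points.

The pairs $(c_0/c_1,c_1/c_2)$ fill an open subset of $G\times G$. By
Lemma~\ref{isogeny}, any two-dimensional torus $A$ has an isogeny onto one of these
$A_c$. Taking the inverse image once more, we obtain a lamination
$\Lambda'\subset A$ of dimension less than $2+\kappa$. By the remark above, it
contains an exceptional one.

(ii) The lamination $\Lambda'$ is again invariant under $-1$ and avoids the
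$2$-torsion points. So $\Lambda'/\pm1$ lies in the Kummer surface of $A$, and
contains an exceptional lamination. Next, the Kummer surface of $A_\varepsilon$ is a
K3 surface containing $S_\varepsilon$ as an open subset. Apply
Proposition~\ref{open} to its Kuranishi family. By Lemma~\ref{ergodic}, every K3
surface with irrational period plane occurs among the nearby fibres.

(iii) Let $\Lambda$ be the lamination in $A=\bbC^2/\Gamma$, and let
$D=A\setminus\Lambda$. In a bidisc where $\Lambda$ is a union of graphs $f_\alpha$,
the function $\sup_\alpha(-\log|w-f_\alpha(z)|)$ is plurisubharmonic on $D$ and
tends to infinity at $\Lambda$. So $D$ is locally Stein, and its inverse image
$\widetilde D\subset\bbC^2$ is pseudoconvex. Both are connected, since $\Lambda$ has
Hausdorff dimension less than $3$.

By a theorem of Hirschowitz \cite{Hirschowitz}, a locally Stein domain in a compact
homogeneous complex manifold is Stein, unless it contains a relatively compact
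non-constant integral curve of a holomorphic vector field. Suppose that $D$ contains
such a curve, with direction $v\in\bbC^2$. Then $\widetilde D$ contains a non-empty
open set of complex lines parallel to $v$. Let $r_v$ be the distance to the boundary
of $\widetilde D$ along such lines. The function $-\log r_v$ is plurisubharmonic, and
equals $-\infty$ on an open set, hence everywhere. So $\Lambda$ is invariant under
translation by $\bbC v$, and its leaves are the orbits of $\bbC v$. The Haar measure
on the closure of an orbit then gives a transverse invariant measure. This is a
contradiction, so $D$ is Stein. \hf

\begin{remark} {\rm The closed positive currents directed by a lamination correspond
to its transverse invariant measures (see \cite{Ghys2}). So the theorem of
P\'erez-Garrand\'es \cite{PG} applies to the laminations in Theorem~\ref{main} (i).
Each of them directs exactly one positive $dd^c$-closed current of mass one, and this
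current is not closed.}
\end{remark}

\begin{remark} {\rm A very general torus or K3 surface contains no compact curve, and
is covered by Theorem~\ref{main}. Our argument does not reach every K3 surface. When
the period plane contains a rational class, its orbit is not dense, and we do not know
whether it meets the open set of Proposition~\ref{open}. We make no claim about other
compact K\"ahler surfaces.}
\end{remark}

\begin{example} {\rm We describe the leaves in the model. In the coordinates
$(y_0,y_1)$, the torus $A_\varepsilon$ is the quotient of $(\bbC^*)^2$ by the group
generated by $(-\varepsilon^4,-\varepsilon^{-2})$ and
$(\varepsilon^{-2},-\varepsilon^4)$. A leaf of the lamination in
$A_\varepsilon/\pm1$ is made of pairs of pants, glued according to a component of the
trivalent graph on $K$ which joins each $\alpha$ to $\tau\alpha$. If $\alpha$ is not
eventually periodic, its component is a tree. So all but countably many leaves are
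homeomorphic to the complement of a Cantor set in the sphere.}
\end{example}

\end{document}
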